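\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{problem}{Problem}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}

\begin{document}

\title{Approximately counting $H$-colourings of $P_t$-free graphs in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H$ be a graph in which no two vertices have two common neighbours. Groenland et al.\ showed that the partition function of list homomorphisms from a $P_t$-free graph to $H$ can be computed in subexponential time. For every $t$ and every such loopless $H$, we give a fully polynomial randomised approximation scheme for this partition function and for each of its coefficients. In particular, the 3-colourings of a $P_t$-free graph can be approximately counted and sampled in polynomial time. If $H$ has loops, the same holds for $P_t$-free graphs of bounded clique number. The condition on $H$ is best possible: once twins are identified, every other $H$ gives a problem that is \#BIS-hard on bipartite $P_8$-free graphs. Along the way, we prove that the set of all colourings is represented exactly by a decomposable circuit of polynomial size.
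\end{abstract}

\section{Introduction}

All graphs are finite and simple, except that the target graph $H$ may have loops. A graph is \emph{$P_t$-free} if it has no induced path on $t$ vertices, and \emph{$(P_t,K_k)$-free} if it also has no clique on $k$ vertices.

Deciding 4-colourability is NP-complete for $P_7$-free graphs \cite{Huang}, while 3-colourability of $P_7$-free graphs can be decided in polynomial time \cite{Bonomo}. For general $t$, Groenland, Okrasa, Rz\k{a}\.zewski, Scott, Seymour and Spirkl \cite{GORSSS} showed that 3-colourings, and many other kinds of homomorphisms, can be counted in time $2^{O(\sqrt{tn\log n})}$ on $n$-vertex $P_t$-free graphs. Dell, Husfeldt and Nikabadi \cite{DHN} recently obtained a bound of the same form for equitable 3-colourings. After the work of Gartland and Lokshtanov \cite{GL} on independent sets, the time for 3-colouring was reduced to $n^{O(\log^2n)}$ \cite{PPR}, and this was extended to list homomorphisms in \cite{OR21}. For sparse induced subgraph problems in graphs of bounded clique number, polynomial-time algorithms are known when $t=7$ \cite{CCKPR}.

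In this paper we reach polynomial time, for every $t$, for approximate counting and sampling. These tasks contain the decision problem, and in general they appear to be much harder. For instance, approximately counting the 3-colourings of a bipartite graph is at least as hard as \#BIS, the problem of approximately counting independent sets in bipartite graphs \cite{DGGJ}.

We use the framework of \cite{GORSSS}. An \emph{instance} $(G,L)$ is a graph $G$ with a list $L_v\subseteq V(H)$ for each vertex $v$. A \emph{list $H$-colouring} is a map $f$ with $f(v)\in L_v$ for all $v$ and $f(u)f(v)\in E(H)$ for all $uv\in E(G)$. Given non-negative rational weights $w_{v,h}$, the \emph{partition function} is
\[
p_{(G,L)\to H}(x)=\sum_f\prod_{v\in V(G)}w_{v,f(v)}x_{f(v)},
\]
where the sum is over all list $H$-colourings. We write $Z$ for its value at $x=(1,\dots,1)$. An \emph{FPRAS} estimates a quantity within a factor $1\pm\epsilon$, with probability at least $3/4$, in time polynomial in the input size and $1/\epsilon$. Our main result is the following.

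\begin{theorem}\label{thm:main}
Fix $t$, $k$ and a graph $H$ with $|N_H(h)\cap N_H(h')|\le1$ for all distinct $h,h'$. For $(P_t,K_k)$-free graphs $G$, there is an FPRAS for $Z$ and for every coefficient of $p_{(G,L)\to H}$. If $Z>0$, a colouring can be sampled with probability proportional to its weight, up to total variation distance $\epsilon$, in time polynomial in the input size and $1/\epsilon$. If $H$ has no loops, all of this holds for all $P_t$-free graphs.
\end{theorem}

\begin{corollary}
For fixed $t$ and $k$, there is an FPRAS for each of the following:
\begin{itemize}
\item the number of 3-colourings of a $P_t$-free graph, with or without lists and prescribed sizes of the colour classes;
\item the independent set polynomial of a $(P_t,K_k)$-free graph at arbitrary non-negative weights, and so in particular \#BIS on $P_t$-free graphs.
\end{itemize}
\end{corollary}

The theorem rests on an exact description of the set of all colourings. A \emph{DNNF} \cite{Darwiche} is a Boolean circuit whose inputs are literals, whose gates are $\vee$ and $\wedge$, and in which the subcircuits entering any $\wedge$-gate involve disjoint sets of variables. We encode $f$ by variables $y_{v,h}$, where $y_{v,h}$ is true exactly when $f(v)=h$. Call an instance \emph{tight} if, for every edge $uv$ of $G$, any two colours in $L_u$ have at most one common neighbour in $L_v$. For $H$ as in Theorem~\ref{thm:main}, every instance is tight.

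\begin{theorem}\label{thm:circuit}
Fix $t$, $k$ and any graph $H$. Given a tight instance $(G,L)$ with $G$ a $(P_t,K_k)$-free graph, one can construct in deterministic polynomial time a DNNF whose models are exactly the list $H$-colourings.
\end{theorem}

Theorem~\ref{thm:main} then follows from the FPRAS for DNNFs of Meel and de Colnet \cite{MdC}. The circuit also gives deterministic algorithms for the decision and minimum cost problems, and linear programmes of polynomial size (Section~\ref{sec:ext}).

Two vertices of $H$ are \emph{twins} if they have the same neighbourhood. Identifying twins and adding their weights does not change $Z$. The next result therefore turns Theorem~\ref{thm:main} into a dichotomy for approximating $Z$ on $P_t$-free graphs, for all loopless $H$ and all $t\ge8$.

\begin{proposition}\label{prop:hard}
If $H$ has no twins and some two vertices of $H$ have two common neighbours, then approximating $Z$ for bipartite $P_8$-free graphs is \#BIS-hard.
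\end{proposition}

To prove Theorem~\ref{thm:circuit}, we fix a colouring $f$ and cut $G$ recursively along sets on which $f$ can be described by naming boundedly many vertices. The difficulty is that these descriptions accumulate. We replace many old descriptions by a few new ones, each of which is the neighbourhood of a connected set. A new description may have to refer to older ones, but we show that a long sequence of such references yields a long induced path.

The observation that many short paths in a $P_t$-free graph must touch one another also underlies \cite{GL,PPR}. The combination of the minimax theorem with VC-dimension used in Lemma~\ref{lem:sep} goes back to work on clique--stable set separation \cite{BLT} and sample compression \cite{MY}.

\section{Separating paths in $P_t$-free graphs}\label{sec:sep}

In this section and the next we fix $H$, $t\ge3$ and $k$, a tight instance $(G,L)$ with $G$ a $(P_t,K_k)$-free graph, and one list $H$-colouring $f$. We write $V=V(G)$. Unless stated otherwise, constants depend only on $H,t,k$. The arguments in these two sections prove existence and need not be algorithmic.

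For $X\subseteq V$, let $N(X)$ be the set of vertices outside $X$ with a neighbour in $X$, and let $N[X]=X\cup N(X)$. Two sets \emph{touch} if they intersect or are joined by an edge, and are \emph{anticomplete} otherwise. A \emph{chain} is a sequence $Q_1,\dots,Q_t$ of connected sets in which $Q_i$ and $Q_j$ touch exactly when $|i-j|\le1$. The graph $G$ has no chain, since a shortest path from $Q_1$ to $Q_t$ in their union would have at least $t$ vertices.

\subsection{Cells and descriptions}

Call $u,u'$ \emph{rivals} if $L_u=L_{u'}$ and $f(u)\ne f(u')$. If $y$ is adjacent to rivals $u,u'$, then by tightness $f(y)$ is the only colour in $L_y$ adjacent to both $f(u)$ and $f(u')$. In particular, two rivals never have two common neighbours that are rivals.

For $\Phi\subseteq V$, let $\cl(\Phi)$ be obtained from $\Phi$ by repeatedly adding a vertex that has two rival neighbours in the current set. A \emph{cell of $\Phi$} is the vertex set of a component of $G-\cl(\Phi)$. A set is \emph{free} if none of its vertices has two rival neighbours outside it. Cells are free. A free set disjoint from $\Phi$ is also disjoint from $\cl(\Phi)$, as one sees by considering the first of its vertices to be added. We will often use the following consequence:
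\begin{equation}\label{eq:cell}
\text{a cell of $\Psi$ that is disjoint from $\Phi$ lies in a cell of $\Phi$.}
\end{equation}

The \emph{cost} of a set of vertices is the least number of the following operations needed to produce it. None of them refers to $f$.
\begin{itemize}
\item Take a singleton, or the set of all vertices with a given list.
\item From sets $X,Y$ already produced, form $X\cup Y$, $V\setminus X$, $N(X)$, or the union of the components of $G[X]$ that meet $Y$.
\item Regard sets $(X_h)_{h\in V(H)}$ already produced as the classes of a partial colouring. Extend it, in a fixed order, by the rule above for a vertex with two rival neighbours, and return one specified class. (Return $\emptyset$ if any step is impossible.)
\end{itemize}
A set $\Phi$ is \emph{$q$-known} if $\Phi\cap f^{-1}(h)$ has cost at most $q$ for every $h$. Singletons are $O(1)$-known. If $\Phi,\Phi'$ are $q$-known and $X$ has cost at most $q$, then $\Phi\cup\Phi'$, $\Phi\cap X$ and $\cl(\Phi)$ are $O(q)$-known. Also, each cell $D$ of $\Phi$ has cost $O(q)$, and $N(D)\subseteq\cl(\Phi)$ is $O(q)$-known.

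Our aim is the following decomposition.

\begin{theorem}\label{thm:dec}
There is a constant $q$, depending only on $H,t,k$, and a family $\cD$ of connected sets that contains the components of $G$, such that for every $D\in\cD$:
\begin{itemize}
\item $D$ has cost at most $q$ and $N(D)$ is $q$-known;
\item there is a non-empty $q$-known set $S\subseteq D$ such that all components of $G[D\setminus S]$ belong to $\cD$.
\end{itemize}
\end{theorem}

\subsection{Ambiguous paths}

By a theorem of Gy\'arf\'as \cite{Gyarfas}, the chromatic number of $G$ is at most a constant $\chi$. It follows that the neighbourhoods of $G$ form a set system of bounded VC-dimension. Indeed, a large shattered set contains a large shattered independent set $S$. Some class of a proper $\chi$-colouring realises a $1/\chi$ fraction of the traces on $S$, so by the Sauer--Shelah lemma it shatters $t$ vertices of $S$. This gives an induced $P_t$.

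A \emph{test} is a set $N(y)\cap N(y')$, where possibly $y=y'$. The system of all tests and singletons has bounded VC-dimension, and so does its dual. We use the theorem of Vapnik and Chervonenkis \cite{VC} that, in a set system of VC-dimension $d$, every probability distribution has an \emph{$\eta$-approximation} of size bounded in terms of $d$ and $\eta$. This is a multiset from its support whose uniform distribution gives each set of the system the correct measure up to $\eta$. In particular, it meets every set of measure more than $\eta$.

Let $W\subseteq V$. A distribution $\nu$ on $V$ is \emph{$(\eta,W)$-ambiguous} if
\begin{itemize}
\item all vertices in its support have the same list and the same colour, and
\item there is a distribution $\rho$, called its \emph{partner}, supported on $W$ together with the rivals of these vertices, such that $|\nu(N)-\rho(N)|\le\eta$ for every test $N$.
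\end{itemize}
We regard paths as ordered. A family of induced paths is \emph{$(\eta,W)$-ambiguous} if there is a random member, of fixed length, whose $i$th vertex has an $(\eta,W)$-ambiguous distribution for every $i$. When $W=\emptyset$ we say \emph{$\eta$-ambiguous}.

\begin{lemma}\label{lem:sep}
For every $\eta>0$ there is $q_0=q_0(\eta)$ with the following property. If a family $\cP$ of induced paths is not $(\eta,W)$-ambiguous, then some $q_0$-known set disjoint from $W$ meets every path in $\cP$.
\end{lemma}

\begin{proof}
By splitting $\cP$ into boundedly many subfamilies, we may assume that all its paths have $\ell<t$ vertices, the $i$th of which has list $\Lambda_i$ and colour $h_i$. Let $Y_i$ consist of $W$ and the vertices with list $\Lambda_i$ and colour other than $h_i$. If some $Y_i$ is empty, take the set of all vertices with list $\Lambda_i$.

Otherwise consider the following game. The minimiser chooses $v_1\dots v_\ell\in\cP$ and $y_i\in Y_i$ for every $i$. The maximiser chooses an index $i$, a test $N$ and a sign $\sigma$. The payoff is $\sigma(1_N(v_i)-1_N(y_i))$. If the value were at most $\eta$, an optimal mixed strategy for the minimiser would show that $\cP$ is $(\eta,W)$-ambiguous.

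So the maximiser has a random triple $(I,N,\sigma)$ such that the functions $\phi_i(v)=\mathbb E[\sigma1_{I=i}1_N(v)]$ satisfy
\[
\sum_i\bigl(\phi_i(v_i)-\phi_i(y_i)\bigr)>\eta
\]
for every choice of the minimiser. Each $\phi_i(v)$ is a difference of the measures of two sets in a system of bounded VC-dimension. We may therefore replace the distribution by one of bounded support, changing each $\phi_i(v)$ by at most $\eta/(2t)$. The sums remain positive, so every path in $\cP$ has $v_i\in R_i$ for some $i$, where
\[
R_i=\{v: L_v=\Lambda_i,\ \phi_i(v)>\max\nolimits_{y\in Y_i}\phi_i(y)\}.
\]
Now $\phi_i(v)$ depends only on the membership of $v$ in boundedly many tests, so $R_i$ has bounded cost. Since $R_i$ avoids $Y_i$, it avoids $W$ and all its vertices have colour $h_i$. Thus $\bigcup_iR_i$ is as required.
\end{proof}

\begin{lemma}\label{lem:amb}
(a) Independent vertices drawn from two $\eta$-ambiguous distributions are adjacent with probability at most $(2\eta)^{1/4}$.

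(b) An $\eta$-ambiguous family of paths has a $2\eta$-ambiguous subfamily of size at most $s_0=s_0(\eta)$.
\end{lemma}

\begin{proof}
(a) Let the probability be $\alpha$. Draw $u,u'$ from the first distribution and $v,v'$ from the second, independently. By Cauchy--Schwarz, both of $u,u'$ are adjacent to both of $v,v'$ with probability at least $\alpha^4$. Drawing $u'$, and then $v'$, from the partner distributions instead changes this probability by at most $\eta$ each time. It then becomes zero, because $u,u'$ are rivals and so are $v,v'$.

(b) Take an $\eta$-approximation for the sets of paths whose $i$th vertex lies in a given test.
\end{proof}

\subsection{Traps}

We will shortly fix a small constant $\gamma>0$. Call a set \emph{basic} if it is $q_0(\gamma)$-known. Distinct non-adjacent vertices $a,b$ of a set $E\subseteq V$ are \emph{separable in $E$} if some basic set meets the interior of every $a$--$b$ path in $G[E]$. A \emph{trap for $E$} is a singleton, or a set $N(a)\cap N(b)$ where $a,b$ are either rivals or separable in $E$.

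\begin{lemma}\label{lem:trap}
For every $\epsilon>0$ there is $\delta>0$ such that the following holds whenever $\gamma\le\delta$. Let $\mu$ be a distribution on $E$ such that two independent samples are equal or adjacent with probability at least $\epsilon$. Then some trap for $E$ has measure at least $\delta$.
\end{lemma}

\begin{proof}
Put $\alpha=\epsilon/(2\chi)$ and $\beta=\alpha^{t+1}/2$. Let $\delta\le\beta$ be small, and suppose that every trap has measure less than $\delta$. Two samples are then adjacent with probability at least $\epsilon/2$, so some independent set $U$ satisfies $\mathbb E_{v\sim\mu}\,\mu(N(v)\cap U)\ge\alpha$.

Draw $a_0,\dots,a_t$ independently from $\mu$. By convexity,
\[
\mathbb E\Bigl[1_{a_0,\dots,a_t\in U}\;\mu\Bigl(\bigcap_iN(a_i)\Bigr)\Bigr]=\mathbb E_{v\sim\mu}\,\mu(N(v)\cap U)^{t+1}\ge2\beta .
\]
So with probability at least $\beta$, all $a_i$ lie in $U$ and their common neighbourhood has measure at least $\beta$. In that event no two of them are separable.

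For each ordered pair of distinct non-adjacent vertices of $E$ that are not separable, Lemma~\ref{lem:sep} shows that the interiors of the induced paths between them in $G[E]$ form a $\gamma$-ambiguous family. Fix a distribution witnessing this. Given $a_0,\dots,a_t$, draw $P_1,\dots,P_t$ independently, with $P_i$ from the distribution for $(a_{i-1},a_i)$. If that pair has no distribution, put $P_i=\emptyset$.

If $\nu$ is $\gamma$-ambiguous with partner $\rho$, then
\[
\mathbb E_{y\sim\mu}\,\nu(N(y))^2\le\gamma+\mathbb E_{y\sim\mu}\,\nu(N(y))\rho(N(y))
=\gamma+\mathbb E_{u\sim\nu,\,u'\sim\rho}\,\mu(N(u)\cap N(u'))\le2\delta,
\]
because $u,u'$ are rivals. Hence for $l\notin\{i-1,i\}$, the vertex $a_l$ has a neighbour in $P_i$ with probability at most $t\sqrt{2\delta}$. By Lemma~\ref{lem:amb}(a), an edge joins $P_i$ and $P_l$, for $i\ne l$, with probability at most $t^2(2\delta)^{1/4}$. Two given $a_i$ coincide with probability at most $\delta$.

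For small $\delta$, all these bad events together have probability less than $\beta$. So with positive probability, the sets $Q_i=P_i\cup\{a_{i-1},a_i\}$ are connected and no edge joins $Q_i$ to $Q_l$ when $|i-l|\ge2$. Such $Q_i$ and $Q_l$ are also disjoint, since each is connected and has at least two vertices. This is a chain, a contradiction.
\end{proof}

We use traps to cut the connections between $m$ \emph{terminals} $T_1,\dots,T_m$, which are of one of two kinds.
\begin{itemize}
\item[(I)] The $T_j$ are pairwise anticomplete connected sets. We put $\partial_j=N(T_j)$.
\item[(II)] The $T_j$ are distinct singletons. We put $\partial_j=T_j$.
\end{itemize}
A \emph{web in $E$} consists of a set $J\subseteq[m]$ with $|J|\ge m/2$ and, for each ordered pair of distinct $j,l\in J$, an induced path in $G[E]$ from $\partial_j$ to $\partial_l$. In case (I) we require this path to be anticomplete to $T_i$ for all $i\in J\setminus\{j,l\}$.

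\begin{lemma}\label{lem:web}
There are constants $\delta,c,m_0$ such that the following holds whenever $\gamma\le\delta$. For any $E$ and any $m\ge m_0$ terminals, there are at most $c$ traps for $E$ whose union meets some path of every web in $E$.
\end{lemma}

It is important that $c$ does not depend on $m$.

\begin{proof}
Take any distribution on webs. Let $\mu$ be the distribution of the vertex obtained by drawing a web, then a uniform ordered pair of distinct elements of its set $J$, and then a uniform vertex of the corresponding path.

Draw $t$ independent webs, with sets $J_1,\dots,J_t$, and independent uniform $j_0,\dots,j_t\in[m]$. By convexity, the expected value of $|\bigcap_iJ_i|/m$ is at least $2^{-t}$. By convexity again, if $m$ is large then the $j_i$ are distinct and all lie in $\bigcap_iJ_i$ with probability at least $\epsilon_0=2^{-t(t+1)-1}$.

In this event, let $P_i$ be the path of the $i$th web for $(j_{i-1},j_i)$. The sets $T_{j_{i-1}}\cup P_i\cup T_{j_i}$ are connected, and consecutive ones intersect. They do not form a chain, so $P_i$ touches $P_l$ for some $l\ge i+2$. Thus, for some fixed $i$ and $l\ge i+2$, both paths are defined and touch with probability at least $\epsilon_0/t^2$.

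The random choices defining $P_i$ and $P_l$ are independent, and each possible choice is at most as likely as in the definition of $\mu$. Hence two samples from $\mu$ are equal or adjacent with probability at least $\epsilon=\epsilon_0/t^4$. By Lemma~\ref{lem:trap}, some trap has $\mu$-measure at least $\delta$.

By the minimax theorem, there is now a distribution on traps such that every web has a vertex that lies in a random trap with probability at least $\delta$. A $\delta/2$-approximation of this distribution, for the dual set system, gives the required traps.
\end{proof}

From now on we fix $\delta,c,m_0$ as in Lemma~\ref{lem:web}, and put
\[
\theta=\frac1{2t^4},\qquad\gamma=\min(\delta,\theta/8).
\]

\section{Guards and the decomposition}\label{sec:guards}

There is a constant $p$ with the following property. Suppose that a random path $P$ witnesses that a family is $(2\gamma,W)$-ambiguous. Then there is a set $\Pi$ of at most $p$ vertices such that
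\begin{equation}\label{eq:pins}
\Pr(y\text{ has a neighbour in }P)\le t\theta\quad\text{for all }y\notin N[W]\cup\cl(\Pi).
\end{equation}
To see this, take for each position of $P$ a $\theta/2$-approximation of its distribution $\nu$ and of the partner $\rho$, and let $\Pi$ be the union of these. If $\nu(N(y))\ge\theta$, then $\rho(N(y))>\theta/2$, so $y$ has a neighbour in both approximations. Either the second neighbour lies in $W$, or the two neighbours are rivals and $y\in\cl(\Pi)$.

We define \emph{guards} recursively. A guard of \emph{depth} 1 is a connected set $C$, and we put $\Pi_C=\emptyset$. A guard of depth $d>1$ is a connected set $C$ together with a guard $C'$ of depth $d-1$ (its \emph{parent}), a set $\Pi_C$ of at most $p$ vertices, and a random induced path $P_C$ from $N[C]$ to $N(C')$. Its \emph{ancestors} are $C'$ and the ancestors of $C'$. We require that:
\begin{itemize}
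\item $C$ is anticomplete to all its ancestors, and $P_C$ is always anticomplete to all of them other than $C'$;
\item for every ancestor $C''$, both $C$ and $P_C$ are disjoint from $\cl(\Pi_{C''})$;
\item \eqref{eq:pins} holds for $P=P_C$, $W=C$ and $\Pi=\Pi_C$.
\end{itemize}

\begin{lemma}\label{lem:depth}
Every guard has depth at most $t$.
\end{lemma}

\begin{proof}
Suppose that $C_{i+1}$ is the parent of $C_i$ for $1\le i\le t$. Draw the paths $P_i=P_{C_i}$ independently. Let $Q_1=P_1$. For $2\le i\le t$, let $Q_i$ consist of $P_i$ and an induced path in $C_i$ that touches both $P_{i-1}$ and $P_i$, chosen as a function of these two paths. Each $Q_i$ is connected and has at most $2t$ vertices, and consecutive ones touch.

Let $l\ge i+2$. Then $Q_i$ is disjoint from $N[C_l]\cup\cl(\Pi_{C_l})$ and is independent of $P_l$. By \eqref{eq:pins}, a vertex of $Q_i$ has a neighbour in $P_l$ with probability at most $2t^2\theta$. If this does not happen, then $Q_i$ is also disjoint from $P_l$, because $P_l$ starts in $N[C_l]$. So $Q_i$ is then anticomplete to $Q_l\subseteq C_l\cup P_l$. Summing over all pairs, $Q_1,\dots,Q_t$ is a chain with probability at least $1-t^4\theta>0$, a contradiction.
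\end{proof}

Put
\[
m=\max(m_0,\,2c(p+2)),\qquad r=(p+1)\,t\,(m+c+1)\,m+m.
\]
Constants $q_1\le\dots\le q_t$ will be chosen in the next proof. A guard $C$ of depth $d$ is \emph{cheap} if $C$ has cost at most $q_d$ and $N(C)$ is $q_d$-known.

A \emph{frame} $F=(\cC,\Pi)$ consists of a set $\Pi$ of vertices and a set $\cC$ of cheap guards that contains the parents of its members. Its \emph{weight} is $(p+1)|\cC|+|\Pi|$. We write
\[
\Pi^*=\Pi\cup\bigcup_{C\in\cC}\Pi_C,\qquad\Phi(F)=\Pi^*\cup\bigcup_{C\in\cC}N(C).
\]
A \emph{piece} of $F$ is a cell of $\Phi(F)$ that is disjoint from, and hence anticomplete to, every member of $\cC$.

The next lemma is the key step. It turns a separable pair into two guards whose costs are controlled by their depths alone.

\begin{lemma}\label{lem:key}
The constants $q_1,\dots,q_t$ can be chosen so that the following holds. Let $E$ be a piece of a frame $F=(\cC,\Pi)$ of weight at most $r$, and let $a,b$ be separable in $E$. Then there are anticomplete cheap guards $A,B\subseteq E$ with $a\in A$ and $b\in B$, each of depth 1 or with its parent in $\cC$, such that every cell of $\Phi(F)\cup N(B)$ that meets $A$ lies in $A$.
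\end{lemma}

\begin{proof}
Write $\Phi=\Phi(F)$. Let $K(v,\Psi)$ consist of $v$ and all cells of $\Psi$ that meet $N[v]$. This set is connected, it shrinks as $\Psi$ grows, and its neighbourhood lies in $\cl(\Psi)$. So if $\Psi$ is $q$-known, then $K(v,\Psi)$ has cost $O(q)$ and its neighbourhood is $O(q)$-known. If $v\in E$ and $\Psi\supseteq\Phi$, then $K(v,\Psi)\subseteq E$.

For $W\subseteq E$ and $C\in\cC$, let $\cP(W,C)$ be the family of induced paths from $N[W]$ to $N(C)$ that are disjoint from $\cl(\Pi^*)$ and anticomplete to all ancestors of $C$. This family grows with $W$. Say that $W$ is \emph{linked} to $C$ if $\cP(W,C)$ is $(2\gamma,W)$-ambiguous. Let $\Phi_W\subseteq\Phi$ be the union of $\Pi^*$ and the sets $N(C)$ for which $W$ is linked to $C$.

\medskip\noindent
\emph{Claim 1. Suppose that $\Psi\supseteq\Phi_W$ meets every path in $\cP(W,C)$ whenever $W$ is not linked to $C$. Then every cell of $\Psi$ that touches $W$ is disjoint from $\Phi$.}

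\smallskip
Otherwise, take a shortest path in such a cell from $N[W]$ to $\Phi$. It avoids $\cl(\Pi^*)$, so it ends in $N(C)$ for some $C\in\cC$. Choose such a $C$ of least depth. For every ancestor $C'$ of $C$, the path avoids $N(C')$ and starts outside $C'$, so it is anticomplete to $C'$. Thus the path belongs to $\cP(W,C)$. It therefore meets $\Psi$, whether or not $W$ is linked to $C$, which is a contradiction.

\medskip\noindent
\emph{Claim 2. If $v\in E$ and $W=K(v,\Phi\cup\Theta)$, then $W=K(v,\Phi_W\cup\Theta\cup R')$, where $R'$ is a union of at most $r$ basic sets.}

\smallskip
For each $C$ to which $W$ is not linked, Lemma~\ref{lem:sep} gives a basic set that avoids $W$ and meets every path in $\cP(W,C)$. Let $R'$ be the union of these sets, and let $\Psi=\Phi_W\cup\Theta\cup R'$. The cells of $\Phi\cup\Theta$ that meet $N[v]$ avoid $\Psi$. By Claim 1, the cells of $\Psi$ that meet $N[v]$ avoid $\Phi\cup\Theta$. The claim follows from \eqref{eq:cell}.

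\medskip
Let $R_0$ be a basic set witnessing that $a,b$ are separable. For $R\supseteq R_0$, put
\[
B_R=K(b,\Phi\cup R),\qquad A_R=K(a,\Phi\cup N(B_R)).
\]
The set $B_R\setminus\{b\}$ lies in $E\setminus R_0$, so $a\notin N[B_R]$. It follows that $A_R$ is anticomplete to $B_R$. As $R$ grows, $N[B_R]$ shrinks, and so by \eqref{eq:cell} the set $A_R$ grows.

\medskip\noindent
\emph{Claim 3. There is a union $R\supseteq R_0$ of boundedly many basic sets such that, for each $C\in\cC$, either $A_R$ is linked to $C$ or $R$ meets every path in $\cP(A_R,C)$.}

\smallskip
Let $\cJ(R)$ be the set of those $C\in\cC$ for which $\cP(A_R,C)$ is $2\gamma$-ambiguous. This set grows with $R$, and $A_R$ is linked to each of its members. Let $s_0=s_0(\gamma)$ be as in Lemma~\ref{lem:amb}(b). Start with $R=R_0$. As long as $\cJ(R)$ can be enlarged by adding at most $s_0r$ basic sets to $R$, add them. This stops after at most $r$ rounds.

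Now let $C\notin\cJ(R)$. Let $\cP_C$ be the union of the families $\cP(A_{R\cup R'},C)$ over all unions $R'$ of at most $r$ basic sets. If $\cP_C$ were $\gamma$-ambiguous, then at most $s_0$ of its paths would form a $2\gamma$-ambiguous family, and adding at most $s_0r$ basic sets would put $C$ into $\cJ(R)$. So by Lemma~\ref{lem:sep}, some basic set $R_C$ meets every path in $\cP_C$. The set $R\cup\bigcup_{C\notin\cJ(R)}R_C$ satisfies the claim.

\medskip
Fix $R$ as in Claim 3, and let $A=A_R$ and $B=B_R$. By the definition of $A$, every cell of $\Phi\cup N(B)$ that meets $A$ lies in $A$. We still have to describe $A$ without using any guard to which $A$ is not linked.

Let $B'=K(b,\Phi_A\cup R)$, so that $B'\supseteq B$. Suppose that a cell of $\Phi_A\cup R$ meets $N[b]$ and touches $A$. By Claims 1 and 3 it avoids $\Phi\cup R$, so it lies in $B$, which is impossible. Hence $B'$ is anticomplete to $A$. The cells that make up $A$ therefore avoid $N(B')$. Conversely, a cell of $\Phi\cup N(B')$ that meets $N[a]$ is not contained in $B'$, so it avoids $N[B']\supseteq N(B)$. By \eqref{eq:cell},
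\[
A=K(a,\Phi\cup N(B')).
\]

Let $W$ be $A$ or $B$. Let $d$ be the largest depth of a guard to which $W$ is linked, with $d=0$ if there is none. Apply Claim 2, with $\Theta=N(B')$ if $W=A$ and with $\Theta=R$ if $W=B$. This describes $W$ using only $\Phi_W$ and boundedly many basic sets and vertices. So $W$ has cost at most $q'$ and $N(W)$ is $q'$-known, where $q'$ is a constant if $d=0$ and is bounded in terms of $q_d$ otherwise. We choose $q_1,q_2,\dots$ in turn so that $q_{d+1}\ge\max(q',q_d)$.

If $d=0$, regard $W$ as a guard of depth 1. Otherwise take as its parent a guard $C$ of depth $d$ to which it is linked. Let $P_W$ witness that $\cP(W,C)$ is $(2\gamma,W)$-ambiguous, and take $\Pi_W$ from \eqref{eq:pins}. The conditions on ancestors hold because $W\subseteq E$ and by the definition of $\cP(W,C)$. So $W$ is a guard of depth $d+1$, which is at most $t$ by Lemma~\ref{lem:depth}, and it is cheap.
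\end{proof}

Call a frame \emph{sparse} if its guards can be ordered so that each touches at most $m+c$ earlier ones. We now show that the weight of a sparse frame can be reduced once it reaches $r$.

\begin{lemma}\label{lem:reduce}
Let $D$ be a piece of a sparse frame $F=(\cC,\Pi)$ of weight $r$. There is an $O(1)$-known set $S\subseteq D$ such that every component of $G[D\setminus S]$ is a piece of a sparse frame of weight less than $r$.
\end{lemma}

\begin{proof}
If $|\Pi|\ge m$, choose $m$ vertices of $\Pi$ as terminals of kind (II). Otherwise $|\cC|\ge t(m+c+1)m$. By Lemma~\ref{lem:depth}, at least $(m+c+1)m$ members of $\cC$ are not the parent of any member. Since $F$ is sparse, $m$ of these are pairwise anticomplete. Choose them as terminals of kind (I).

For $J\subseteq[m]$, let $F^J$ be the frame obtained by deleting the terminals whose index is not in $J$. Whenever we delete a guard $C$, we add $\Pi_C$ to $\Pi$. Then $F^J$ has weight at most $r-(m-|J|)$, and
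\[
\Phi(F^J)=\Phi(F^\emptyset)\cup\bigcup_{j\in J}\partial_j .
\]
Let $E$ be the cell of $\Phi(F^\emptyset)$ that contains $D$. It is a piece of $F^\emptyset$.

Take the traps for $E$ given by Lemma~\ref{lem:web}. Let $X$ consist of the vertices of the singleton traps and the rival pairs that define traps. Let the remaining traps be defined by separable pairs $(a_i,b_i)$, for $1\le i\le s$. Apply Lemma~\ref{lem:key} to $F^\emptyset$ and each of these pairs to obtain guards $A_i,B_i$.

A \emph{choice} $\sigma$ selects one of $A_i,B_i$ for every $i$. Let $F^J_\sigma$ be obtained from $F^J$ by adding the selected guards and the vertices of $X$. This increases the weight by at most $c(p+2)\le m/2$. The frame $F^J_\sigma$ is sparse: a new guard lies in $E$, so it can touch only terminals and other new guards. Moreover, every trap lies in $\cl(\Phi(F^J_\sigma))$, since $N(a_i)\cap N(b_i)\subseteq N(A_i)\cap N(B_i)$.

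For $v\in D$, let $\sigma(v)$ select $B_i$ if $v\in A_i$, and $A_i$ otherwise. Write $\Phi_\sigma=\Phi(F^{[m]}_\sigma)$, and put
\[
S=\{v\in D: v\in\cl(\Phi_{\sigma(v)})\}.
\]
There are boundedly many choices, so $S$ is $O(1)$-known.

Let $v\in D\setminus S$ and $\sigma=\sigma(v)$, and let $D'\subseteq D$ be the cell of $\Phi_\sigma$ that contains $v$. If $v\in A_i$, then $D'\subseteq A_i$ by Lemma~\ref{lem:key}. If $v\notin A_i$, then $D'$ avoids $N(A_i)$ and so is anticomplete to $A_i$. Hence $\sigma(u)=\sigma$ for all $u\in D'$, and $D'$ is anticomplete to the selected guards. It also follows that any two sets $D'$ arising in this way are equal or anticomplete. So these sets are exactly the components of $G[D\setminus S]$.

Choose $J$ minimal such that $D'$ is a cell of $\Phi(F^J_\sigma)$. Then $D'$ is a piece of $F^J_\sigma$, and it suffices to show that $|J|<m/2$. For $j\in J$, let $D_j$ be the cell of $\Phi(F_\sigma^{J\setminus\{j\}})$ that contains $D'$. By minimality and \eqref{eq:cell}, it meets $\partial_j$. It lies in $E$, and it avoids all the chosen traps and all $\partial_i$ with $i\in J\setminus\{j\}$.

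For distinct $j,l\in J$, the connected set $D_j\cup D_l$ therefore contains an induced path from $\partial_j$ to $\partial_l$. In case (I), this set is anticomplete to $T_i$ for $i\in J\setminus\{j,l\}$, because it avoids $N(T_i)$ and contains $D'$. If $|J|\ge m/2$, these paths form a web that misses all the chosen traps, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dec}]
Let $\cD$ be the family of all pieces of sparse frames of weight at most $r$. The components of $G$ are the pieces of the empty frame. For each of these frames $\Phi(F)$ is $O(1)$-known, which gives the first assertion.

Given $D\in\cD$, choose a sparse frame $F=(\cC,\Pi)$ of least weight that has $D$ as a piece. If the weight is less than $r$, add a vertex $v\in D$ to $\Pi$ and take $S=D\cap\cl(\Phi(F)\cup\{v\})$. Otherwise take $S$ from Lemma~\ref{lem:reduce}. It is non-empty by the choice of $F$.
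\end{proof}

\section{Algorithm and time analysis}\label{sec:alg}

The family $\cD$ depends on $f$, but its members and their coloured boundaries all come from one list of polynomial length. The algorithm tries everything on this list.

\begin{proof}[Proof of Theorem~\ref{thm:circuit}]
Let $q$ be as in Theorem~\ref{thm:dec}, and let $n=|V(G)|$. There are $n^{O(1)}$ sets of cost at most $q$, and we can list them in polynomial time by running all sequences of at most $q$ operations. Call a partial colouring \emph{listed} if all its colour classes are among these sets.

Create an $\vee$-gate $\Gamma(D,g)$ for every non-empty set $D$ of cost at most $q$ and every listed partial colouring $g$ with domain $N(D)$. It has one input for each listed partial colouring $g'$, with non-empty domain $S\subseteq D$, such that:
\begin{itemize}
\item $g\cup g'$ is a list $H$-colouring of $G[S\cup N(D)]$;
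\item for every component $D'$ of $G[D\setminus S]$, the gate $\Gamma(D',(g\cup g')|_{N(D')})$ exists.
\end{itemize}
This input is the conjunction of those gates and of the literals that encode $g'$ on $S$. A gate with no inputs is false. The output of the circuit is the conjunction of the gates $\Gamma(D,\emptyset)$ over the components $D$ of $G$.

The circuit has polynomial size, and it is acyclic because $|D'|<|D|$. It is a DNNF because $\Gamma(D,g)$ involves only variables of vertices in $D$. By induction on $|D|$, every model of $\Gamma(D,g)$ encodes a list $H$-colouring of $G[D]$ that is compatible with $g$. So every model of the circuit encodes a list $H$-colouring of $G$.

Conversely, let $f$ be a list $H$-colouring, and take $\cD$ from Theorem~\ref{thm:dec}. By induction on $|D|$, using $g'=f|_S$, the gate $\Gamma(D,f|_{N(D)})$ accepts $f$ for every $D\in\cD$. Hence the circuit accepts $f$.
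\end{proof}

We use the following result of Meel and de Colnet \cite{MdC}.

\begin{theorem}\label{thm:mdc}
There is an FPRAS for the number of models of a given DNNF. A model can be sampled almost uniformly in time polynomial in the size of the DNNF and the inverse of the error.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Construct the circuit of Theorem~\ref{thm:circuit}. After scaling, we may assume that the weights are integers less than $2^b$, with $b$ polynomial in the input size. Give each vertex $v$ its own $b$ new variables. Wherever the circuit assigns colour $h$ to $v$, add the condition that these variables spell a binary number less than $w_{v,h}$. This condition has a DNNF of size $O(b)$. Each colouring $f$ now corresponds to exactly $\prod_vw_{v,f(v)}$ models, so Theorem~\ref{thm:mdc} gives the FPRAS for $Z$ and the sampler.

To obtain a coefficient, first make all $\wedge$-gates binary. Then make one copy of each gate for each of the at most $(n+1)^{|V(H)|}$ vectors of colour class sizes. A copy of an $\wedge$-gate is the disjunction, over all ways of splitting its vector, of the conjunctions of the corresponding copies of its two inputs. This gives a DNNF for the colourings with prescribed class sizes, and we proceed as before.

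Finally, if $H$ has no loops, we test whether $G$ has a clique on $|V(H)|+1$ vertices. If it does, the partition function is zero. Otherwise we take $k=|V(H)|+1$.
\end{proof}

The exponent of the running time depends on $H$, $t$ and $k$ and is very large. We have made no attempt to optimise it.

\section{Extensions}\label{sec:ext}

We first prove that the condition on $H$ is needed. A hardness result of a similar kind, for weighted homomorphisms, appears in \cite{OR20}.

\begin{proof}[Proof of Proposition~\ref{prop:hard}]
Let $a\ne b$ have common neighbours $c\ne d$ in $H$. As there are no twins, after renaming we can choose $e\in N_H(a)\setminus N_H(b)$ and $g\in N_H(c)\setminus N_H(d)$. Note that $e\ne c$ and $g\notin\{a,b\}$.

Let $F$ be a bipartite graph with parts $X,Y$ and $n$ vertices. Make $X$ complete to $Y$, give the vertices of $X$ the list $\{a,b\}$, and give those of $Y$ the list $\{c,d\}$. For each edge $xy$ of $F$, add $s$ paths $xuvy$ with new vertices $u,v$. Give $u$ the list $\{c,e\}$. Give $v$ the list $\{a,g\}$ if $eg\notin E(H)$, and the list $\{b,g\}$ otherwise.

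The resulting graph is bipartite. An induced path has at most three vertices in $X\cup Y$, these are consecutive, and there are at most two further vertices at each end. So the graph is $P_8$-free.

With rows $a,b$ and columns $c,d$, the numbers of ways to colour $u$ and $v$ in the two cases are
\[
\begin{pmatrix}3&2\\2&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}3&1\\2&1\end{pmatrix}.
\]
Scaling rows and columns, and swapping the columns in the second case, gives $\left(\begin{smallmatrix}1&1\\1&\beta\end{smallmatrix}\right)$ with $\beta=3/4$ or $\beta=2/3$. The scaling can be realised by weights on $X\cup Y$, and then $Z=\sum_{U\subseteq V(F)}\beta^{s|E(F[U])|}$. This exceeds the number of independent sets of $F$ by at most $2^n\beta^s$. Taking $s=O(n+\log(1/\epsilon))$ completes the reduction.
\end{proof}

Evaluating the circuit with $\min$ in place of $\vee$ and $+$ in place of $\wedge$ finds a colouring of minimum cost in deterministic polynomial time, also with prescribed class sizes. In particular, this decides whether a $P_t$-free graph has a 3-colouring, or an equitable one. The convex hull of the models of a DNNF has an extended formulation of size polynomial in the circuit \cite{CDD}. So the list 3-colouring polytopes of $P_t$-free graphs, and the stable set polytopes of $(P_t,K_k)$-free graphs, have polynomial extension complexity.

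Okrasa and Rz\k{a}\.zewski \cite{OR21} defined a class of \emph{predacious} graphs $H$. They showed that list $H$-colouring of $P_t$-free graphs takes quasi-polynomial time when $H$ is not predacious. For predacious $H$ and some $t$, they showed that a subexponential algorithm would contradict the Exponential Time Hypothesis. For loopless $H$, the tractable side of their dichotomy is in fact polynomial.

\begin{corollary}
If $H$ is not predacious, then list $H$-colourability can be decided in polynomial time for $(P_t,K_k)$-free graphs. If $H$ also has no loops, this holds for all $P_t$-free graphs.
\end{corollary}

\begin{proof}
A \emph{predator} consists of two pairs of vertices that are complete to each other, where the two vertices of each pair have incomparable neighbourhoods. By the factorisation theorem stated in \cite[Section 2]{OR21}, list $H$-colouring of $G$ reduces in polynomial time to list $H'$-colouring of induced subgraphs of $G$, where $H'$ ranges over the \emph{factors} of $H$. If $H$ is not predacious, then by definition each factor is a bi-arc graph or has no predator.

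Bi-arc graphs admit a polynomial-time algorithm on all inputs \cite{FHH}. If $H'$ has no predator, repeatedly delete a colour from a list when its neighbourhood is contained in that of another colour in the list. This preserves the answer and produces a tight instance, so Theorem~\ref{thm:circuit} applies. For loopless $H$ we bound the clique number as before.
\end{proof}

Our results fall short of a polynomial-time version of the theorem of \cite{GORSSS} in two respects. First, our circuit may accept a colouring in many ways, so it does not count exactly. Second, when $H$ has loops we need bounded clique number, both to bound the VC-dimension and in Lemma~\ref{lem:trap}.

\begin{problem}
For fixed $t$, can the 3-colourings of a $P_t$-free graph be counted exactly in polynomial time? Is there an FPRAS for the independent set polynomial of all $P_t$-free graphs?
\end{problem}

\end{document}
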